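\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\Csm}{\#\mathcal{C}^{\mathrm{sm}}(\mathbb{F}_p)}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\res}{res}

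\title{Zeros of Vologodsky functions and Quadratic Chabauty}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a nonzero Vologodsky function of length $n$ on a curve of genus $g\ge2$ over $\Q_p$, with $p$ odd, has at most $n\,\Csm+c(g,n)$ zeros, where $\cC$ is the minimal regular model. No assumption is made on the reduction. It follows that the fibers in the Quadratic Chabauty theorem of Besser, M\"uller and Srinivasan have at most $2\,\Csm+c(g)$ elements, and one can take $c(g)=(g-1)(g^2+7g-2)$ for large $p$. We construct curves over $\Q$ which show that the coefficient $2$ is optimal. The earlier general bounds, due to Balakrishnan--Dogra and Betts, require good reduction and have a coefficient of size $16g^3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $C/\Q$ be a nice curve of genus $g\ge2$, and let $r$ be the Mordell--Weil rank of its Jacobian $J$. The $p$-adic methods for finding $C(\Q)$ produce a locally analytic function on $C(\Q_p)$ whose possible values at rational points are known in advance. One then wants to know how many $p$-adic points share these values. When $r<g$, the function is an abelian integral. Coleman~\cite{Col} proved that it has at most
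\begin{equation}\label{eq:coleman}
\#C(\F_p)+2g-2
\end{equation}
zeros if $p>2g$ is a prime of good reduction. The same holds for bad reduction, with $\#C(\F_p)$ replaced by the number $\Csm$ of smooth $\F_p$-points of the minimal regular model $\cC/\Z_p$; see~\cite{LT,MP}.

Quadratic Chabauty, developed for rational points by Balakrishnan and Dogra~\cite{BD18}, reaches beyond $r<g$. Besser, M\"uller and Srinivasan~\cite{BMS} recast it in terms of $p$-adic Arakelov theory and extended it to bad reduction. Their hypotheses are that $r=g$, that the closure of $J(\Q)$ has finite index in $J(\Q_p)$, and that $L$ is a line bundle on $J$, nonzero in $\NS(J)$, whose pullback under an Abel--Jacobi map $\iota$ over $\Q$ is trivial. The canonical $p$-adic height $\hat h_L$ then extends to a quadratic polynomial in abelian logarithms. Subtracting its local component at $p$ gives
\begin{equation}\label{eq:F}
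F=\hat h_L\circ\iota-\log_p\circ1\colon C(\Q_p)\to\Q_p .
\end{equation}
Their main result~\cite[Theorem~1.1]{BMS} says that $F(C(\Q))$ lies in a finite set $T$, determined by the local heights away from $p$, and that the fibers of $F$ are finite.

Bounds for these fibers are known when $p$ is a prime of good reduction. Balakrishnan and Dogra~\cite{BD19} obtained $(16g^3+15g^2-16g+10)\,\#C(\F_p)$, times a factor greater than $1$ which depends on $p$. For hyperelliptic curves their coefficient of $\#C(\F_p)$ is linear in $g$. Betts~\cite{Bet} lowered the cubic polynomial to $16g^3-12g+4$ and treated Coleman functions of any weight. Our main result determines the best coefficient, for every type of reduction. Put $\kappa_p=(p-1)/(p-2)$ for odd $p$, and $\kappa_2=4$.

\begin{thm}\label{T:QC}
Let $F$ be the function~\eqref{eq:F} and let $t\in\Q_p$.
\begin{enumerate}
\item[(a)] There is an effectively computable $c(g)$ such that, for every odd $p$,
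\[
\#F^{-1}(t)\le 2\,\Csm+c(g).
\]
In particular $\#C(\Q)\le\#T\cdot(2\,\Csm+c(g))$. If $p$ exceeds an effectively computable $p_0(g)$, then $c(g)$ can be replaced by $(g-1)(g^2+7g-2)$.
\item[(b)] For every $p$ we have $\#F^{-1}(t)\le\kappa_p(g+1)\bigl(\Csm+(g-1)(g+2)\bigr)$.
\item[(c)] The coefficient $2$ in \textup{(a)} is optimal. There is an absolute constant $c_0$ such that, for every $p\ge5$, some curve $C/\Q$ of genus $2$ with good reduction at $p$ satisfies the hypotheses above and has $0\in T$ and $\#F^{-1}(0)\ge2\,\#C(\F_p)-c_0$.
\end{enumerate}
\end{thm}

The upper bounds follow from a statement about all Vologodsky functions. The \emph{length} of such a function is the number of integrations needed to construct it. Its \emph{order} is the order of its minimal linear differential equation. See \S\ref{S:length} for the definitions.

\begin{thm}\label{T:main}
Let $C/\Q_p$ be a nice curve of genus $g\ge2$. Let $F\ne0$ be a Vologodsky function on $C$ of length at most $n$ and order at most $N$, where $N>n\ge1$. Let $Z(F)$ be the number of its zeros in $C(\Q_p)$, counted with multiplicity. There are effectively computable $c(g,n)$ and $p_0(g,n)$ such that:
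\begin{enumerate}
\item[(a)] $Z(F)\le n\,\Csm+c(g,n)$ for every odd $p$;
\item[(b)] $Z(F)\le n\,\Csm+(g-1)\bigl(N(N-1)+2n(N-1-n)\bigr)$ for $p>p_0(g,n)$;
\item[(c)] $Z(F)\le\kappa_p\bigl((N-1)\,\Csm+N(N-1)(g-1)\bigr)$ for every $p$.
\end{enumerate}
\end{thm}

For an abelian integral we have $n=1$ and $N=2$, and the bound in (b) is Coleman's. Theorem~\ref{T:main} also covers the whole range $g\le r<g+\rk\NS(J)-1$ considered in~\cite{BMS}, with coefficient $2^{r-g+1}$ (Corollary~\ref{C:higher}). For $r=g+1$ this coefficient is $4$, whereas the one in~\cite[\S1.2]{Bet} is superexponential in $g$.

We outline the proof for large $p$. Parametrize a residue class by $pt$ with $t\in\Z_p$. The Hodge filtration and Frobenius determine a scaling of $F$ whose reduction on each class is a polynomial in $t$ of degree at most $n$. The coefficient of $t^n$ is given by an $n$-differential on the special fiber. If this differential is nonzero, then it has few zeros, and all other classes contain at most $n$ zeros of $F$. If it is zero, then the polynomials have degree at most $n-1$, but they could vanish identically. Their constant terms are the values of a rational function whose degree is of the size of $p$, so counting its zeros by the degree gives nothing. We use Stepanov's method to show that it is nonzero on most classes. The zero saved on each of these pays for the remaining classes.

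Several ingredients have predecessors. Differential operators were used to count zeros in~\cite{BD19,Bet}, and our estimate on one disc adapts an argument of Dwork and Robba~\cite{DR}. The reduction of a polylogarithm on a residue disc was computed by Besser~\cite{BesP}. The integral structure in Section~\ref{sec:frob} is an explicit form of the one used by Hadian~\cite{Had}, following Faltings. We use Bombieri's version~\cite{Bom} of Stepanov's method, which was applied to truncated logarithms and polylogarithms by Mit'kin, Heath-Brown and Ghosh--Ward; see~\cite{HB96,GW}. The decomposition into discs and annuli is due to Stoll~\cite{Sto}. Our examples combine $2$-descent with the Green--Tao theorem, as in work of Koymans--Pagano~\cite{KP} and Zywina~\cite{Zyw}.

We do not determine the best secondary term (see Remark~\ref{R:secondary}). The constants $p_0$ and $c$ given by the proof are very large, and we have not computed them. Note also that Vojta's method bounds $\#C(\Q)$ independently of $T$ and $p$~\cite{DGH}. It says nothing about the $p$-adic sets studied here, which are the ones that Quadratic Chabauty computes.

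The paper is organized as follows. Section~\ref{sec:vol} recalls Vologodsky functions and proves Theorem~\ref{T:main}(c). Section~\ref{sec:frob} studies Frobenius structures modulo $p$. Large and small primes are treated in Sections~\ref{sec:large} and~\ref{sec:small}. Section~\ref{sec:qc} contains the applications to Quadratic Chabauty.

\subsection{Notation}
A curve is \emph{nice} if it is smooth, projective and geometrically integral. We write $\ord$ for the valuation with $\ord(p)=1$, and a bar for reduction modulo $p$. A quantity is \emph{bounded} if it is at most an effectively computable function of $g$ and $n$. The letter $c$ denotes bounded quantities, not always the same. We say that $p$ is \emph{large} if it exceeds a suitable bounded number.

\section{Vologodsky functions on curves}\label{sec:vol}

In this section and in Sections~\ref{sec:large} and~\ref{sec:small}, $C$ is a nice curve of genus $g\ge2$ over $\Q_p$.

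\subsection{Length and order}\label{S:length}
A Vologodsky function on $C$ is represented by a triple $(M,v,s)$. Here $M$ is a unipotent connection on $C$, the vectors $v_P\in M_P$ are compatible with Vologodsky's parallel transport~\cite{Vol}, and $s\colon M\to\cO_C$ is a map of vector bundles. The function is $F(P)=s(v_P)$. It has \emph{length at most $n$} if $M$ can be chosen with a filtration
\begin{equation}\label{eq:filt}
M=M^0\supset M^1\supset\dots\supset M^{n+1}=0
\end{equation}
whose graded pieces are trivial connections. These are the $n$-iterated functions of~\cite[\S3.4]{BMS}. Length is subadditive in products.

Every $F$ has a minimal representative, which is a subquotient of all others and stays minimal on open subsets~\cite[\S4]{BesT}. We always use it. Thus $v$ lies in no proper subconnection, and $\ker s$ contains no nonzero subconnection. The rank of $M$ is the \emph{order} of $F$. By minimality, it equals the dimension of the $\Q_p(C)$-span of $F$ and its derivatives. A fiber of $M$ is a cyclic module over the de Rham fundamental group, so the order is at most $\sum_{i\le n}(2g)^i$, which is bounded.

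From now on $F\neq0$ has length at most $n$, and $N$ denotes its exact order.

\subsection{Comparison with Coleman integration}\label{S:compare}
The set $C(\Q_p)$ is the disjoint union of the residue classes of the points of $\cC^{\rm sm}(\F_p)$. Consider the components of $\cC^{\rm sm}_{\F_p}$ which have an $\F_p$-point. By~\cite{AW} and~\cite[Theorem~4.1 and \S5]{Sto}, all but boundedly many of them are grouped into boundedly many chains of $(-2)$-curves, each of which contracts to a double point $zw=p^\ell$. The formal fiber of such a point is an annulus
\begin{equation}\label{eq:annulus}
\mathbb{A}=\{0<\ord z<\ell\}.
\end{equation}
The components of the chain correspond to the circles $\ord z=m$ with $m=1,\dots,\ell-1$, and each has $p-1$ smooth $\F_p$-points.

\begin{prop}\label{P:compare}\hfill
\begin{enumerate}
\item[(a)] Let $Y_0\subset\cC^{\rm sm}_{\F_p}$ be open, affine and geometrically connected. On the points reducing to $Y_0$, $v$ is a Coleman horizontal section of the restriction of $M$ to the weak completion of $\cC$ along $Y_0$. In particular, on each residue class $F$ is given by a power series which converges on the open residue disc.
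\item[(b)] On $\mathbb{A}$ we have $M\cong(V\otimes\cO,\ d-E\,dz/z)$, where $E$ maps each step $V^i$ of the filtration~\eqref{eq:filt} into $V^{i+1}$. On the circle $\ord z=m$ we have $v=\exp(E\log z)\,v(m)$, where $\log p=0$ and $v(m)\in V[m]$ is a polynomial of bounded degree which is constant modulo $V^1$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a regular semistable model over a finite extension whose dual graph has vertices for the components in question. We use two results of Katz and Litt~\cite[\S1.2 and \S3]{KL}. First, iterated integrals of length at most $n$ of harmonic $1$-forms on the graph pair perfectly with its path module modulo $I^{n+1}$, where $I$ is the augmentation ideal. Second, Vologodsky transport is Berkovich--Coleman transport along the unique element of augmentation $1$ in the completed path module on which all iterated integrals of positive length vanish.

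If both endpoints lie over the same vertex, this element is the trivial path. This proves (a).

On $\mathbb{A}$ every form is a multiple of $dz/z$ plus an exact form, which gives the normal form of $M$. A harmonic form is constant along the segment of the graph corresponding to $\mathbb{A}$. So iterated integrals along this segment, from circle $1$ to circle $m$, are polynomials in $m$. The canonical element is therefore this segment composed with an element of the group algebra which, modulo $I^{n+1}$, is a polynomial in $m$ of bounded degree. The ideal $I^{n+1}$ acts as zero on $M$, and a change of branch multiplies $v(m)$ by $\exp(amE)$ for a constant $a$. Finally, $v$ is constant in the trivial connection $M/M^1$. This proves (b).
\end{proof}

\subsection{Zeros on a residue disc}\label{S:disc}
Choose subconnections $M_1\subset\dots\subset M_N=M$ with $M_i$ of rank $i$. On a residue disc, choose horizontal sections $v_1,\dots,v_N$ such that $v_1,\dots,v_i$ span $M_i$. The functions $y_i=s(v_i)$ are analytic on the open disc, and they are linearly independent by minimality. For a coordinate $x$ and $\partial=d/dx$, put $W_0=1$ and
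\[
W_i=\det(\partial^{j-1}y_k)_{1\le j,k\le i}\;dx^{i(i-1)/2}.
\]
The determinant is the value of $s\wedge\partial s\wedge\dots\wedge\partial^{i-1}s$ on a horizontal generator of the trivial connection $\det M_i$. Hence $W_i$ is a nonzero global section of $(\Omega^1_C)^{\otimes i(i-1)/2}$. In particular $W_1$ is constant, and
\[
\alpha_i=W_{i-1}W_{i+1}/W_i^2\qquad(1\le i\le N-1)
\]
is a rational $1$-form with boundedly many zeros and poles. By the classical factorization of Frobenius, the differential equation satisfied by the $y_i$, and hence by $s$, is
\begin{equation}\label{eq:factor}
d\circ\frac{d}{\alpha_{N-1}}\circ\dots\circ\frac{d}{\alpha_1}\,(y)=0 .
\end{equation}

For $\xi\in\cC^{\rm sm}(\F_p)$, let $Z(\xi)$ be the number of zeros of $F$ in $C(\Q_p)$ which reduce to $\xi$. Let $w(\xi)$ be the number of geometric zeros of $W_N$ in the open residue disc of $\xi$. Both are counted with multiplicity, so that
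\begin{equation}\label{eq:sumw}
\sum_\xi w(\xi)\le N(N-1)(g-1).
\end{equation}

\begin{lemma}\label{L:disc}
We have $Z(\xi)\le\kappa_p(N-1+w(\xi))$. If $p>N+w(\xi)$ and $p$ is odd, then $Z(\xi)\le N-1+w(\xi)$.
\end{lemma}

\begin{proof}
Let $x$ identify the residue disc with the open unit disc, and use $dx$ to view the $W_i$ as functions. Let $|\cdot|_r$ be the Gauss norm of radius $r<1$, so that $|\partial f|_r\le r^{-1}|f|_r$. The monic operator of order $N$ which kills the $y_i$ is a product of factors $\partial-\partial u/u$ with $u=W_i/W_{i-1}$. By induction on $k$, all its solutions satisfy
\[
\partial^ky=\sum_{j<N}g_{kj}\,\partial^jy,\qquad |g_{kj}|_r\le r^{j-k}.
\]
By Cramer's rule, $W_Ng_{kj}$ is analytic on the open disc. Hence
\[
|W_Ng_{kj}|_r\le\lim_{r'\to1}|W_N|_{r'}\le r^{-w(\xi)}|W_N|_r ,
\]
and so $|\partial^kF|_r\le r^{-(N-1+w(\xi))}|F|_r$.

Take $r=p^{-e}$, and let $k$ be the number of geometric zeros of $F$ with $|x|\le r$. The $k$th term of the power series $F$ has norm $|F|_r$, so $|\partial^kF|_r\ge|k!|\,r^{-k}|F|_r$. We obtain
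\[
ek-\ord(k!)\le e(N-1+w(\xi)).
\]
For odd $p$, take $e=1$ and use $\ord(k!)\le k/(p-1)$. For the second claim, note that $k-\ord(k!)\ge p-1$ when $k\ge p$. For $p=2$, take $e=2$ and cover the residue class by two discs of radius $1/4$.
\end{proof}

Summing over $\xi$ and using~\eqref{eq:sumw} proves Theorem~\ref{T:main}(c).

\section{Frobenius structures modulo $p$}\label{sec:frob}

In this section we study the values of iterated Coleman integrals at Teichm\"uller points. The main results are Propositions~\ref{P:frob} and~\ref{P:step}. We assume that $p$ is large, and in particular that $p>2n+2$.

Let $X/\Z_p$ be a smooth projective curve with geometrically connected fibers of bounded genus $g'$. Let $D\subset X$ be an \'etale divisor of bounded degree $\delta\ge1$, and put $Y=X\setminus D=\operatorname{Spec}A$. A subscript $0$ denotes the special fiber. We fix $x\in A$ with poles of bounded order, such that $d\bar x$ has no zero on $Y_0$ and $\bar x$ vanishes at some $\bar b\in Y_0(\F_p)$.

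Let $R=\cO_D[[z]]$ be the completion of $\cO_X$ along $D$, and let $\cR$ be the $p$-adic completion of $R[1/z]$. The $p$-adic completion $\hat A$ embeds in $\cR$. The weak completion $A^\dagger$ consists of those elements of $\hat A$ whose Laurent expansions converge on some annulus $r<|z|<1$. A form is \emph{logarithmic} if it lies in $R\,dz/z$.

Let $\phi$ be the lift of Frobenius to $A^\dagger$ with $\phi(x)=x^p$. It extends to $\cR$ by Hensel's lemma, since $dx/dz\in\cR^\times$. Each residue class in $Y(\Z_p)$ contains one fixed point of $\phi$, its \emph{Teichm\"uller point}. Let $b$ be the one above $\bar b$.

\subsection{A universal connection}
Let $\omega_1,\dots,\omega_{g'+\delta-1}$ be a basis of $H^0(X,\Omega^1(D))$. Let $b_1,\dots,b_{g'}\in z^{-2g'}R$ represent a basis of $H^1(X,\cO)=R[1/z]/(A+R)$. Then
\begin{equation}\label{eq:split}
\cR=\hat A+R+\textstyle\sum_j\Z_pb_j .
\end{equation}
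As $db_j$ has no residues, there is $\eta_j\in\Omega^1_A$ with $\eta_j-db_j\in R\,dz$. The $\omega_i$ and $\eta_j$ form a basis of $H^1_{\rm dR}(Y_{\Q_p})$, which is also the Monsky--Washnitzer cohomology of $Y_0$.

Let $\fu$ be the free nilpotent Lie algebra of class $n$ over $\Z_p$ on generators $\sA_i,\sB_j$, indexed like the $\omega_i,\eta_j$. It is graded by degree, and we write $\fu_1$ for the part of degree one. Let $\fu^{(k)}$ be the part of degree $k$ in the letters $\sA_i$, and put
\[
\fu'=\bigoplus_kp^k\fu^{(k)} .
\]
This is the subalgebra generated by the $p\sA_i$ and $\sB_j$. Let $U$ and $U'$ be the corresponding unipotent groups over $\Z_p$. They have the same generic fiber. We grade their coordinate rings by giving degree $i$ to the exponential coordinates dual to Lie elements of degree $i$.

Products are taken in the truncated enveloping algebra. Gauge transformations are written $\tau\cdot\Theta=\tau\Theta\tau^{-1}+d\tau\,\tau^{-1}$, so that $dv=\Theta v$ implies $d(\tau v)=(\tau\cdot\Theta)\tau v$. Put $\gamma=\exp(-\sum_jb_j\sB_j)$.

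\begin{lemma}\label{L:Omega}
There is a form $\Omega=\Omega^{(0)}+\Omega^{(1)}$, with $\Omega^{(k)}\in\fu^{(k)}\otimes\Omega^1_A$ and with poles of bounded order, such that $\gamma\cdot\Omega$ is logarithmic and the degree one part of $\Omega$ is $\sum\omega_i\sA_i+\sum\eta_j\sB_j$.
\end{lemma}

\begin{proof}
We need $\gamma\cdot\Omega^{(0)}$ and $\gamma\Omega^{(1)}\gamma^{-1}$ to be logarithmic. This holds in degree one. In each higher degree, it prescribes that part of $\Omega^{(k)}$ modulo logarithmic forms, in terms of the parts of lower degree. Since $H^1(X,\Omega^1(D))=0$, any such prescription can be met.
\end{proof}

\begin{lemma}\label{L:normal}
Let $\Theta\in\fu'\otimes A^\dagger dx$ and $\tau\in U'(\cR)$, and suppose that $\tau\cdot\Theta$ is logarithmic. Then there are a Lie homomorphism $\psi\colon\fu\to\fu'$ and elements $\Phi\in U'(A^\dagger)$ and $h\in U'(R)$ such that
\[
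\Theta=\Phi\cdot\psi(\Omega),\qquad\tau\Phi=h\,\psi(\gamma).
\]
\end{lemma}

\begin{proof}
We argue by induction on the degree, starting from $\psi=0$ and $\Phi=h=1$. Suppose that both equations hold in degrees less than $k$, and work modulo degrees greater than $k$. Then
\[
\Theta=\Phi\cdot\psi(\Omega)+\theta,\qquad\tau\Phi=h\,\psi(\gamma)e^{-f},
\]
with $\theta$ and $f$ central of degree $k$. Hence $\tau\cdot\Theta=h\cdot\psi(\gamma\cdot\Omega)+\theta-df$, so $\theta-df$ is logarithmic.

By~\eqref{eq:split}, write $f=f_0+f_1+\sum b_j\mathsf{b}_j$, where $f_0$ has coefficients in $\hat A$, $f_1$ has coefficients in $R$, and $\mathsf{b}_j\in\fu'$. The form $\theta-df_0-\sum\eta_j\mathsf{b}_j$ is defined over $\hat A$ and is logarithmic. It therefore equals $\sum\omega_i\mathsf{a}_i$ with $\mathsf{a}_i\in\fu'$. In particular $df_0$ is overconvergent, and the Laurent expansions show that $f_0$ is too.

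Now add $\mathsf{a}_i$ to $\psi(\sA_i)$ and $\mathsf{b}_j$ to $\psi(\sB_j)$, and replace $\Phi$ and $h$ by $\Phi e^{f_0}$ and $he^{-f_1}$. Both equations then hold in degree $k$.
\end{proof}

\subsection{Integrality of Frobenius}
Let $\bv\colon Y(\Z_p)\to U(\Q_p)$ be the Coleman solution of $d\bv=\Omega\bv$ with $\bv(b)=1$.

\begin{prop}\label{P:frob}
There are a Lie homomorphism $\psi\colon\fu\to\fu'$ and an element $\Phi\in U'(A^\dagger)$ with the following properties.
\begin{enumerate}
\item[(a)] $\phi^*\Omega=\Phi\cdot\psi(\Omega)$ and $\Phi(b)=1$.
\item[(b)] The coordinates of $\bar\Phi\in U'(\cO(Y_0))$ have poles of order at most $cp$.
\item[(c)] $\psi$ induces an isomorphism $\fu_1\to\fu'_1$.
\item[(d)] The map $\Lambda(u)=u\,\psi(u)^{-1}$ is an automorphism of the variety $U_{\Q_p}$, and $\Lambda^*$ is bijective on polynomials of degree at most $m$, for every $m$.
\item[(e)] $\Lambda(\bv(\zeta))=\Phi(\zeta)$ for every Teichm\"uller point $\zeta$.
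\end{enumerate}
\end{prop}

\begin{proof}
Since $\phi^*$ is divisible by $p$ on $1$-forms, $\phi^*\Omega$ has values in $\fu'$. We construct a $\tau$ for it as in Lemma~\ref{L:normal}.

Write $\gamma\cdot\Omega=E_1\,dz/z$, where $E_1\in(\fu^{(0)}+\fu^{(1)})\otimes R$. Put $E_0=1$ and $E_{k+1}=z\,dE_k/dz+E_kE_1$. Let $\phi_0$ be the lift of Frobenius to $\cR$ with $\phi_0(z)=z^p$. Then $\phi_0^*(\gamma\cdot\Omega)$ is logarithmic. The Taylor series of parallel transport,
\[
\Pi=\sum_{k\ge0}\frac{y^k}{k!}\,\phi(E_k),\qquad y=\log\frac{z^p}{\phi(z)}\in p\cR,
\]
is group-like and satisfies $\Pi\cdot\phi^*(\gamma\cdot\Omega)=\phi_0^*(\gamma\cdot\Omega)$. Every word in $E_k$ contains at most $\min(k,n)$ letters $\sA_i$, whereas $\ord(p^k/k!)\ge\min(k,n+1)$. So $\Pi\in U'(\cR)$, and only the terms with $k\le n$ contribute to its reduction. Lemma~\ref{L:normal} with $\tau=\Pi\,\phi(\gamma)$ now gives $\psi$ and $\Phi$. After conjugating $\psi$ by $\Phi(b)$ and replacing $\Phi$ by $\Phi\,\Phi(b)^{-1}$, we have (a).

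Expanding the equation $\phi(x)=x^p$ to first order gives
\[
\frac{\phi(z)-z^p}{p}\equiv\frac{x^p-\phi_0(x)}{p}\,\Bigl(\frac{dx}{dz}\Bigr)^{-p}\pmod p .
\]
Hence the reduction of $y/p$ has a pole of order at most $cp$. The same then holds for $\bar\tau$, and for the reduction of $\tau^{-1}h\,\psi(\gamma)$. This proves (b).

By the degree one part of (a), the endomorphism of $\fu_1$ induced by $\psi$ is the transpose of Frobenius on the cohomology of $Y_0$. Its determinant is $\pm p^{g'+\delta-1}$. Its image lies in $\fu_1'$, which has index $p^{g'+\delta-1}$, so (c) follows.

The eigenvalues of this endomorphism have complex absolute value $\sqrt p$ or $p$. Thus $1-\psi$ is invertible on each quotient of the lower central series of $\fu\otimes\Q_p$. So $\Lambda$ is triangular with invertible diagonal blocks, hence an automorphism, as in~\cite[\S3]{BesT}. The injective map $\Lambda^*$ does not raise degrees, which gives (d).

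By functoriality of Coleman integration, $\phi^*\bv$ and $\Phi\,\psi(\bv)$ are Coleman solutions of the same equation. They agree at $b$, so they are equal. Evaluating at $\zeta$ proves (e).
\end{proof}

Put $\sN=p\,\Omega^{(1)}/dx\in\fu'\otimes A^\dagger$. Its reduction has poles of bounded order. Modulo $p\fu'$ we have $\phi^*\Omega\equiv\phi(\sN)x^{p-1}dx$. In characteristic $p$, part (a) therefore reads
\begin{equation}\label{eq:ode}
x\frac{d\bar\Phi}{dx}=(x\sN)^{(p)}\,\bar\Phi-\bar\Phi\,\psi(x\Omega/dx),
\end{equation}
where $(p)$ means that the coefficients are raised to the $p$th power.

\subsection{Stepanov's method}
Let $\varepsilon\in(0,1]$ be such that $1/\varepsilon$ is bounded.

\begin{prop}\label{P:step}
Let $G\in\cO(Y_0)\otimes\F_p[U']$ be nonzero, of bounded degree and with poles of bounded order. If $p$ is large, then $G(\xi,\bar\Phi(\xi))=0$ for at most $\varepsilon p$ points $\xi\in Y_0(\F_p)$.
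\end{prop}

For the proof we work in the ring $S=\cO(Y_0)\otimes\cO(Y_0)\otimes\F_p[U']$. Define
\[
\ev(f_1\otimes f_2\otimes P)=f_1f_2^p\,P(\bar\Phi),\qquad\res(f_1\otimes f_2\otimes P)=f_1f_2\otimes P .
\]
For $H\in S$ and $\xi\in Y_0(\F_p)$ we have
\begin{equation}\label{eq:evres}
\ev(H)(\xi)=\res(H)(\xi,\bar\Phi(\xi)).
\end{equation}
Let $\Delta$ be the derivation of $S$ which is $x\,d/dx$ on the first factor, is zero on the second, and is given on $U'$ by the vector field
\[
u\mapsto(x\sN)\,u-u\,\psi(x\Omega/dx).
\]
Here the coefficients of $x\sN$ are placed in the second factor and those of $\psi(x\Omega/dx)$ in the first. This vector field strictly lowers degrees. By~\eqref{eq:ode}, we have $\ev\circ\Delta=x\frac{d}{dx}\circ\ev$.

\begin{lemma}\label{L:indep}
Let $H\in S$ be nonzero, of bounded degree and with poles of bounded order in both factors. If $p$ is large, then $\ev(H)\ne0$.
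\end{lemma}

\begin{proof}
Suppose that $\ev(H)=0$. Order the monomials on $U'$ by degree, breaking ties arbitrarily, and let $f$ be the leading coefficient of $H$. Then $f\Delta H-(\Delta f)H$ is killed by $\ev$ and involves only smaller monomials. If it is nonzero, we replace $H$ by it. After boundedly many steps we have $H\ne0$ and $\Delta(H/f)=0$, and the poles are still of bounded order.

Let $k$ be the fraction field of the second factor. The coefficients of $H/f$ are rational functions on $X_0\otimes k$ of degree less than $p$. Write $H/f=H_m+H_{m-1}+\cdots$ in homogeneous parts, with $H_m\neq0$. In degree $m$, the equation $\Delta(H/f)=0$ shows that $H_m$ has coefficients in $k$.

Suppose that $m>0$. In degree $m-1$, each monomial gives an equation
\[
dh+c_0\frac{dx}{x}=\sum c_i\omega_i+\sum c'_j\eta_j ,
\]
where $h$ is a coefficient of $H_{m-1}$ and the constants lie in $k$. The $c_i$ and $c_j'$ on the right are the coefficients of the derivatives of $H_m$ along the left-invariant vector fields given by the degree one parts of $\psi(\sA_i)$ and $\psi(\sB_j)$.

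The residue at $\bar b$ gives $c_0=0$. All pole orders are less than $p$, so $h$ is regular on $Y_0$ and $h-\sum c'_jb_j$ is regular along $D_0$. The $b_j$ form a basis of $H^1(\cO)$, so all $c'_j$ vanish. Then $h$ is constant and all $c_i$ vanish. By Proposition~\ref{P:frob}(c), $H_m$ is killed by a set of generators of $\fu'/p\fu'$, hence by all left-invariant vector fields. All its partial derivatives therefore vanish, which is impossible for $0<m<p$.

Thus $m=0$ and $H=\sum f_i\otimes f_i'$. We may choose the $f_i$ with distinct orders of vanishing at $\bar b$, and these orders lie in $[0,p)$. The nonzero terms $f_if_i'^{\,p}$ then have distinct orders at $\bar b$. So $\ev(H)\ne0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:step}]
Write $\cL(a)=H^0(X_0,\cO(aD_0))$, of dimension $l(a)=a\delta+1-g'$ for $a\ge2g'$. Let $P_m\subset\F_p[U']$ be the space of polynomials of degree at most $m$, and let $r(m)$ be its dimension. Fix a bounded integer $c>2g'$ such that $G\in\cL(c)\otimes P_c$, the coordinates of $\bar\Phi$ lie in $\cL(cp)$, and $\Delta$ raises the sum of the two pole orders by at most $c$.

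Since $r(m-c)/r(m)\to1$, there is a bounded $m\ge c$ with $r(m)-r(m-c)<\varepsilon\,r(m)/20$. Put $B=cm$ and $I=\lceil4\delta B/\varepsilon\rceil$. We look for $H\ne0$ in $\cL(a)\otimes\cL(B)\otimes P_m$ such that
\begin{equation}\label{eq:cond}
\res(\Delta^iH)\in G\cdot\bigl(\cL(a'-c)\otimes P_{m-c}\bigr)\qquad(0\le i<I),
\end{equation}
where $a'=a+B+cI$. The left side lies in $\cL(a')\otimes P_m$. So we have
\[
I\bigl(l(a')r(m)-l(a'-c)r(m-c)\bigr)
\]
linear conditions on $l(a)l(B)r(m)$ unknowns. As $a\to\infty$, the ratio of these numbers tends to
\[
\frac{I}{l(B)}\cdot\frac{r(m)-r(m-c)}{r(m)}<\frac{10}{\varepsilon}\cdot\frac{\varepsilon}{20}.
\]
Hence a solution $H$ exists for some bounded $a$. We may assume $p>\max(a,I)$.

By Lemma~\ref{L:indep}, $\ev(H)$ is a nonzero element of $\cL(a+pB+mcp)\subset\cL(3pB)$. Let $\xi$ be as in the proposition, with $\bar x(\xi)\ne0$. By~\eqref{eq:evres} and~\eqref{eq:cond}, the functions $(x\,d/dx)^i\ev(H)$ vanish at $\xi$ for $i<I$. So $\ev(H)$ vanishes to order at least $I$ there. There are at most $3p\delta B/I\le3\varepsilon p/4$ such points, and $\bar x$ has boundedly many zeros.
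\end{proof}

\section{Zeros for large primes}\label{sec:large}

In this section we prove Theorem~\ref{T:main}(b). Let $K$ be a canonical divisor of $\cC$. Let $\Gamma$ be a connected component of $\cC^{\rm sm}_{\F_p}$ with an $\F_p$-point, let $[\Gamma]$ be its closure, and put $k_\Gamma=K\cdot[\Gamma]$. Since $\cC$ is minimal, we have $k_\Gamma\ge0$ and $\sum_\Gamma k_\Gamma\le2g-2$.

\begin{prop}\label{P:dichotomy}
Let $p$ be large. Then either $Z(\xi)>n$ for at most $nk_\Gamma$ points $\xi\in\Gamma(\F_p)$, or $\sum_{\xi\in\Gamma(\F_p)}Z(\xi)\le n\,\#\Gamma(\F_p)$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{T:main}\textup{(b)}, assuming Proposition~\ref{P:dichotomy}]
If $F$ has order at most $n$, apply Lemma~\ref{L:disc} and~\eqref{eq:sumw}. Otherwise, the proposition shows that $Z(F)-n\,\Csm$ is at most the sum of $Z(\xi)-n$ over a set of at most $n(2g-2)$ points. By Lemma~\ref{L:disc} and~\eqref{eq:sumw}, this sum is at most
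\[
n(2g-2)(N-1-n)+N(N-1)(g-1).\qedhere
\]
\end{proof}

For the rest of the section, we assume that $Z(\xi_i)>n$ for distinct points $\xi_0,\dots,\xi_e\in\Gamma(\F_p)$, where $e=nk_\Gamma$.

\subsection{Lifting a component}
Let $X_0$ be the normalization of $[\Gamma]$, of genus $g'\le g$. Let $\delta_\Gamma$ be the number of geometric points of $X_0\setminus\Gamma$. At most $2(p_a([\Gamma])-g')$ of them lie over singular points of $[\Gamma]$. The others lie on further components of the special fiber, so there are at most $-[\Gamma]^2$ of them. By adjunction,
\begin{equation}\label{eq:adj}
2g'-2+\delta_\Gamma\le k_\Gamma .
\end{equation}
In particular $\delta_\Gamma\le2g$, and $\#\Gamma(\F_p)\ge p-2g\sqrt p-2g$ by Weil's bound.

Choose $P\in C(\Q_p)$ reducing to a point $\bar P$ of $\Gamma$ other than the $\xi_i$. Contract all components of $\cC_{\F_p}$ except $[\Gamma]$; see~\cite[\S6.7, Theorem~1]{BLR}. The result is a normal projective model whose special fiber is geometrically integral of arithmetic genus $g$. On this fiber, line bundles of degree greater than $2g-2$ have no $H^1$. So for $m=2g+2e+2$ there is a section $x$ of $\cO(mP)$ on this model whose reduction has a simple zero at each $\xi_i$.

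Let $D_0$ consist of $X_0\setminus\Gamma$, the point $\bar P$ and the zeros of $d\bar x$. Lift $X_0$ to a smooth projective curve $X/\Z_p$, and lift $D_0$ to an \'etale divisor $D$. Since $m>2g'-2$, the function $\bar x$ lifts to a section of $\cO_X(mD)$. With $\bar b=\xi_0$, these data satisfy the assumptions of Section~\ref{sec:frob}, whose notation we now use. Note that all $\xi_i$ lie in $Y_0$.

The weak completions of $\cC$ and of $X$ along $Y_0$ are \'etale over the affine line through the two lifts of $\bar x$, and they have the same reduction. They are therefore isomorphic over the affine line. We identify them, and write $x$ for both lifts. Then $\Q_p(C)$ and $\Q_p(X)$ both lie in the fraction field of $\hat A$, and both embed in $\cR[1/p]$.

Call $f\in\cR$ \emph{moderate} if there is a bounded $c\ge2$ such that $f\bmod p^k$ has a pole of order at most $c^k$, for every $k\ge1$. Sums, products and derivatives of moderate elements are moderate.

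\begin{lemma}\label{L:moderate}\hfill
\begin{enumerate}
\item[(a)] If $f=\sum a_jz^j$ is moderate and $p$ is large, then $\sum_{j<0}a_jz^j/j$ lies in $\cR$ and is moderate.
\item[(b)] If $f\in\Q_p(C)$ has bounded degree and is a unit at the generic point of $\Gamma$, then $f$ is moderate.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We work in one factor of $\cO_D$ at a time. For $j<0$ we have $p^{\ord j}\le|j|\le c^{\ord a_j+1}$. If $p>c^2$, this forces $2\ord j\le\ord a_j$. Hence $a_j/j$ is integral and $|j|\le(c^2)^{\ord(a_j/j)+1}$.

(b) After adding boundedly many points to $D$, we may assume that $f\in\hat A$. The compositum $\mathcal{K}$ of $\Q_p(C)$ and $\Q_p(X)$ has bounded degree over $\Q_p(x)$. Suppose that $f\bmod p^k$ has poles of order at most $m_k$, where $m_k>2g'$. Choose $f_k\in H^0(X,\cO(m_kD))$ congruent to $f$ modulo $p^k$, and put $h=(f-f_k)/p^k\in\hat A$. The polar divisor of $h$ in $\mathcal{K}$ has degree at most $cm_k$. If $\bar h$ is not constant, then
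\[
[\F_p(X_0):\F_p(\bar h)]\le[\mathcal{K}:\Q_p(h)]\le cm_k,
\]
because a residue degree is at most the degree. So we can take $m_{k+1}=cm_k$, with $c$ independent of $k$.
\end{proof}

\subsection{An integral expression for $F$}
Over $A^\dagger[1/p]$, choose a basis of $M$ which lifts horizontal bases of the graded pieces of~\eqref{eq:filt}. Every $1$-form is a combination of the $\omega_i$ and $\eta_j$ plus an exact form. By induction as in Lemma~\ref{L:normal}, a block unipotent change of basis brings the connection into the form $d-\rho(\Omega)$. Here $\rho$ is a Lie homomorphism from $\fu$ to strictly block triangular matrices over $\Q_p$. By Proposition~\ref{P:compare}(a), on $Y(\Z_p)$ we have
\[
F(P)=G(P,\bv(P)),\qquad\text{where } G=s(\rho(u)v_b)\in A^\dagger\otimes\Q_p[U].
\]
The polynomial $G$ is nonzero and has degree at most $n$ in $u$.

Put $\cP=\Lambda^*\Z_p[U']\subset\Q_p[U]$. By Proposition~\ref{P:frob}(d), we can scale $F$ so that $G$ lies in $A^\dagger\otimes\cP$ and is not divisible by $p$. Identifying $\cP$ with $\Z_p[U']$, we obtain a nonzero reduction $\bar G\in\cO(Y_0)\otimes\F_p[U']$ of degree at most $n$. By Proposition~\ref{P:frob}(e), the elements of $A^\dagger\otimes\cP$ take integral values at $(\zeta,\bv(\zeta))$ for every Teichm\"uller point $\zeta$, and
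\begin{equation}\label{eq:const}
F(\zeta)\equiv\bar G(\bar\zeta,\bar\Phi(\bar\zeta))\pmod p .
\end{equation}

For a Lie element $\mathsf{a}$, let $\lambda_{\mathsf{a}}$ be the derivation of $\Q_p[U]$ induced by $u\mapsto e^{t\mathsf{a}}u$. It strictly lowers degrees. It preserves $\cP$ when $\mathsf{a}\in\fu'$, because $\Lambda(e^{t\mathsf{a}}u)=e^{t\mathsf{a}}\Lambda(u)e^{-t\psi(\mathsf{a})}$. Differentiation of functions of $(P,\bv(P))$ with respect to $x$ is given by $\cD=d/dx+\lambda_{\Omega/dx}$. Since $\Omega^{(0)}$ and $\sN$ have values in $\fu'$, the operator $p\cD$ preserves $A^\dagger\otimes\cP$ and $\cR\otimes\cP$, and
\begin{equation}\label{eq:pD}
p\cD\equiv\lambda_{\sN}\pmod p .
\end{equation}

\begin{lemma}\label{L:poles}
The coefficients of $\bar G$ have poles of bounded order.
\end{lemma}

\begin{proof}
Scale the forms $\alpha_i$ of \S\ref{S:disc} so that $a_i=\alpha_i/dx$ is a unit at the generic point of $\Gamma$. Then $a_i\in\cR^\times$, and $a_i$ is moderate by Lemma~\ref{L:moderate}(b). Put $G_0=G$ and $G_i=a_i^{-1}\cD G_{i-1}$. Then $G_i\in p^{-i}\cR\otimes\cP$. The vector $\rho(u)v_b$ is horizontal with respect to $\cD$, so $\cD G_{N-1}=0$ by~\eqref{eq:factor}.

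Thus $\mathbf{G}=(G_0,\dots,G_{N-1})^{t}$ satisfies $\cD\mathbf{G}\,dx=\Theta\mathbf{G}$, where $\Theta$ has the $\alpha_i$ on its first superdiagonal and zeros elsewhere. We remove the non-logarithmic terms of $\Theta$ one superdiagonal at a time, using Lemma~\ref{L:moderate}(a). This gives an upper unitriangular matrix $\tau$ such that $\tau\cdot\Theta$ is logarithmic and the entries of $\tau$ and $\tau^{-1}$ are moderate. Put $\mathbf{w}=\tau\mathbf{G}$. Its entries lie in $p^{1-N}\cR\otimes\cP$.

Write $\mathbf{w}$ as a polynomial in $u'=\gamma u$. In this variable, the form $\Omega$ in the definition of $\cD$ is replaced by the logarithmic form $\gamma\cdot\Omega$. So the vector $\mathbf{c}$ of all coefficients of $\mathbf{w}$ satisfies $z\,d\mathbf{c}/dz=E\mathbf{c}$, where $E$ is strictly triangular with entries in $R[1/p]$. An element $f\in\cR[1/p]$ with $z\,df/dz\in R[1/p]$ lies in $R[1/p]$. By induction, all entries of $\mathbf{c}$ lie in $R[1/p]$.

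Since $\gamma$ has poles of bounded order, the entries of $\mathbf{w}$ therefore lie in $p^{1-N}z^{-c}R\otimes\cP$. Now $G$ is the first entry of $\tau^{-1}\mathbf{w}$. So $\bar G$ depends on $\tau^{-1}$ only modulo $p^N$, and $\tau^{-1}\bmod p^N$ has poles of bounded order.
\end{proof}

\begin{lemma}\label{L:symbol}
We have $\lambda_{\sN}^nG=\sigma/dx^n$ with $\sigma\in H^0(X,\Omega^1(D_\Gamma)^{\otimes n})$, where $D_\Gamma\subset D$ is the part lifting $X_0\setminus\Gamma$.
\end{lemma}

\begin{proof}
A product of $n+1$ strictly block triangular matrices vanishes. Hence $\lambda_{\sN}^nG=s(\rho(\sN)^n\rho(u)v_b)=\sigma/dx^n$, where
\[
\sigma=p^ns\Bigl(\rho\bigl(\textstyle\sum\omega_i\sA_i\bigr)^nv_b\Bigr).
\]
This expression involves only the blocks of $\rho(\sum\omega_i\sA_i)$ next to the diagonal, and the restriction of $s$ to $M^n$. That restriction is constant, as $M^n$ is a trivial bundle on the proper curve $C$.

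The blocks of $\rho(\Omega)$ next to the diagonal represent extension classes, which come from $H^1_{\rm dR}(C)$. The formal fiber in $C$ of a point of $\Gamma$ is an open disc, so these classes have no residue along $D\setminus D_\Gamma$. The $\eta_j$ have no residues at all. Hence the entries of the blocks of $\rho(\sum\omega_i\sA_i)$ next to the diagonal have poles only along $D_\Gamma$. Finally, $\sigma$ is integral because $\lambda_{\sN}$ preserves $A^\dagger\otimes\cP$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:dichotomy}]
Let $\xi\in Y_0(\F_p)$ have Teichm\"uller point $\zeta$. Parametrize its residue class by $x=x(\zeta)+pt$. Then
\[
F=\sum_{k\ge0}\frac{t^k}{k!}\,\bigl((p\cD)^kG\bigr)(\zeta,\bv(\zeta)).
\]
On polynomials of degree at most $n$ we have $\lambda_{\sN}^{n+1}=0$. By~\eqref{eq:pD}, $(p\cD)^kG$ is divisible by $p^{\lfloor k/(n+1)\rfloor}$. Since $p>2n+2$, this exponent exceeds $\ord(k!)$ for $k>n$, and the difference tends to infinity. So the series lies in $\Z_p\langle t\rangle$ and reduces to a polynomial $F_\xi\in\F_p[t]$ of degree at most $n$. If $F_\xi\neq0$, then $Z(\xi)\le\deg F_\xi$ by Weierstrass preparation.

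By Lemma~\ref{L:symbol}, the coefficient of $t^n$ in $F_\xi$ is $(\bar\sigma/d\bar x^n)(\xi)/n!$. Since $Z(\xi_i)>n$, the section $\bar\sigma$ vanishes at the $nk_\Gamma+1$ points $\xi_i$. By~\eqref{eq:adj} it is a section of a line bundle of degree at most $nk_\Gamma$. Hence $\bar\sigma=0$, and $\deg F_\xi\le n-1$ for all $\xi\in Y_0(\F_p)$.

Apply Proposition~\ref{P:step} to $\bar G$ with $\varepsilon=1/(2N)$, as Lemma~\ref{L:poles} permits. By~\eqref{eq:const}, we get $F_\xi(0)\ne0$ for all but $p/(2N)$ points of $Y_0(\F_p)$. So $Z(\xi)\le n-1$ for all but $p/(2N)+\delta$ points of $\Gamma(\F_p)$. For the remaining points we use Lemma~\ref{L:disc} and~\eqref{eq:sumw}. This gives
\[
\sum_{\xi\in\Gamma(\F_p)}Z(\xi)\le(n-1)\,\#\Gamma(\F_p)+\frac p2+c .
\]
For large $p$ we have $p/2+c\le\#\Gamma(\F_p)$, which completes the proof.
\end{proof}

\section{Zeros for small primes}\label{sec:small}

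In this section we prove Theorem~\ref{T:main}(a). By part (b), we may assume that $p$ is odd and bounded. Then only boundedly many residue classes lie outside the annuli of \S\ref{S:compare}. By Lemma~\ref{L:disc} and~\eqref{eq:sumw}, they contain boundedly many zeros of $F$. For the same reason, there is a bounded $c_1$ such that each circle $\ord z=m$ contains at most $c_1$ zeros. It therefore suffices to prove the following.

\begin{prop}\label{P:annulus}
The function $F$ has at most $n(p-1)(\ell-1)+c$ zeros in $\mathbb{A}(\Q_p)$, where $\mathbb{A}$ is as in~\eqref{eq:annulus}.
\end{prop}

Write the points of $\mathbb{A}(\Q_p)$ as $z=p^m\zeta e^{pt}$, with $\zeta^{p-1}=1$ and $t\in\Z_p$. By Proposition~\ref{P:compare}(b), $F$ is obtained by evaluating
\[
H=s\bigl(\exp(ptE)\,v(m)\bigr)=\sum_{k\in\Z}P_k(t,m)\,z^k\in\cO(\mathbb{A})[t,m].
\]
The $P_k$ have degree at most $n$ in $t$ and degree at most $d$ in $m$, for a bounded $d\ge1$. The coefficient of $t^n$ in $H$ is a constant $\sigma\in\Q_p$, because $s$ is constant on $M^n$ and $v(m)$ is constant modulo $V^1$.

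Let $\nu$ denote the least valuation of a coefficient of a polynomial. For $0<r<\ell$, put
\[
\mu_H(r)=\min_k\bigl(\nu(P_k)+kr\bigr).
\]
This function is concave and piecewise linear, with integer slopes. We use the same notation for other series of this form.

\begin{lemma}\label{L:slopes}
Outside boundedly many intervals of bounded length, the slopes of $\mu_H$ are bounded in absolute value.
\end{lemma}

\begin{proof}
Fix a nonzero holomorphic form $\omega$ on $C$. Cut $(0,\ell)$ at the values of $\ord z$ at the zeros and poles of $\omega$ and of the $\alpha_i$, and work over one of the resulting intervals. There $a_i=\alpha_i/(dz/z)$ is a unit, so $\mu_{a_i}$ is linear. Its slope is bounded in absolute value. Indeed, the slope for the rational function $\alpha_i/\omega$ is at most its degree, and the slope for $\omega/(dz/z)$ is at most $2g-1$ by~\cite[\S2 and Lemma~4.15]{KRZB}.

Let $\theta=z\,\partial/\partial z+p^{-1}\partial/\partial t$. Put $H_0=H$ and $H_i=a_i^{-1}\theta H_{i-1}$. Then $\theta H_{N-1}=0$ by~\eqref{eq:factor}. The last nonzero $H_i$ is killed by $\theta$, so it does not involve $z$ and has slope $0$. We now use descending induction. If $H_i$ has bounded slopes on an interval, then so has $\theta H_{i-1}=a_iH_i$. Say that the latter lie in $[-c,c]$.

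Let $P$ and $Q=(k+p^{-1}\partial/\partial t)P$ be the coefficients of $z^k$ in $H_{i-1}$ and $\theta H_{i-1}$. Then $\nu(P)\le\nu(Q)+1$, so $\mu_{H_{i-1}}\le\mu_{\theta H_{i-1}}+1$. For $k\neq0$, inverting the operator gives $\nu(P)\ge\nu(Q)-(n+1)(1+\ord k)$. If $r\pm1$ lie in the interval, then comparing $r$ with $r\pm1$ gives $\nu(Q)+kr\ge\mu_{\theta H_{i-1}}(r)+|k|-c$. Hence
\[
\nu(P)+kr\ge\mu_{H_{i-1}}(r)+|k|-c-1-(n+1)(1+\ord k).
\]
So only bounded $|k|$ can attain the minimum which defines $\mu_{H_{i-1}}(r)$. This proves the claim for $H_{i-1}$, on an interval shortened by $1$ at each end.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:annulus}]
Choose a bounded $B>0$ with $c_1d\,p^{-B/d}\le p-1$. By Lemma~\ref{L:slopes} and concavity, $\mu_H$ has boundedly many breaks outside the excluded intervals. Discard the boundedly many integers $m$ within distance $B$ of these breaks or intervals, or of $0$ or $\ell$. The remaining integers form boundedly many intervals $I$. For each $I$ there is a $k$ such that
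\[
\nu(P_j)+jm>\nu(P_k)+km+B\qquad\text{for all }j\ne k\text{ and }m\in I .
\]

Call $m\in I$ \emph{regular} if $\nu(P_k(\,\cdot\,,m))\le\nu(P_k)+B$. For such $m$, the $k$th term of
\[
F=\sum_jP_j(t,m)\,p^{jm}\zeta^je^{jpt}
\]
strictly dominates the others. Since $p$ is odd, we have $e^{jpt}\in1+p\Z_p\langle t\rangle$. So the number of zeros in each of the $p-1$ classes on this circle is at most the degree of the reduction of $P_k(\,\cdot\,,m)$, scaled to be primitive.

If $k=0$ and $\ord\sigma\le\nu(P_0)+B$, then every $m\in I$ is regular. Each class then contains at most $n$ zeros, as required.

Otherwise, the reduction has degree at most $n-1$ for every regular $m$. Some coefficient of $p^{-\nu(P_k)}P_k$, viewed as a polynomial in $t$, is a primitive polynomial $f\in\Z_p[m]$. An irregular $m$ satisfies $\ord f(m)>B$, so it is within distance $p^{-B/d}$ of one of the at most $d$ roots of $f$. There are at most $d(p^{-B/d}\#I+1)$ such $m$. The circles in $I$ therefore contain at most
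\[
(n-1)(p-1)\,\#I+c_1d(p^{-B/d}\#I+1)\le n(p-1)\,\#I+c_1d
\]
zeros. Summing over $I$ and adding the discarded circles completes the proof.
\end{proof}

\begin{rk}\label{R:secondary}
One cannot replace the bound in Theorem~\ref{T:main}(a) by $n$ times~\eqref{eq:coleman}. Take a hyperelliptic curve over $\Q_3$ with good reduction and a rational point, so that $\#C(\F_3)\le8$. Its $g$ abelian integrals are algebraically independent, and a quadratic polynomial in them can be made to vanish at any $g(g+3)/2$ points. Hence $c(g,2)\ge g(g+3)/2-16$. We do not know whether the bound $n(\#C(\F_p)+2g-2)$ holds for large $p$.
\end{rk}

\section{Quadratic Chabauty}\label{sec:qc}

In this section $C$ is a nice curve of genus $g\ge2$ over $\Q$ with a rational point. We write $l_1,\dots,l_g$ for the integrals of a basis $\omega_1,\dots,\omega_g$ of its holomorphic forms.

\subsection{Rank equal to the genus}

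\begin{proof}[Proof of Theorem~\ref{T:QC}\textup{(a)} and \textup{(b)}]
By~\cite[\S7.1]{BMS}, $F$ is a nonconstant Vologodsky function on $C$. It is the difference of a polynomial of degree at most $2$ in the $l_i$ and the function $\log_p\circ1$. By~\cite[\S\S3.3--3.4]{BMS}, it has length at most $2$, and on a Zariski open set
\[
dF=\sum_{i=1}^g\omega_i\int\eta_i+\eta_0
\]
for some rational forms $\eta_0,\dots,\eta_g$. So $F-t$ and all its derivatives lie in the $\Q_p(C)$-span of $F$, $1$ and $\int\eta_1,\dots,\int\eta_g$. Thus $F-t$ has order at most $g+2$. Apply Theorem~\ref{T:main} with $n=2$ and $N=g+2$, and note that $(g+2)(g+1)+4(g-1)=g^2+7g-2$.
\end{proof}

\subsection{Rank greater than the genus}
Suppose that $g\le r<g+\rk\NS(J)-1$, and put $e=r-g+1$. Choose line bundles $L_1,\dots,L_e$ on $J$ which are independent in $\NS(J)$ and trivial on $C$. Let $h_j$ be the local component at $p$ of $\hat h_{L_j}\circ\iota$. By~\cite[\S7.2]{BMS}, the vector $(\hat h_{L_j}\circ\iota-h_j)_j$ maps $C(\Q)$ into a finite set $T\subset\Q_p^e$, determined by the local heights away from $p$.

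\begin{cor}\label{C:higher}
For every odd $p$, the set $C(\Q)$ is covered by the zero sets of $\#T$ nonzero polynomials in the $l_i$ and $h_j$, each of length at most $2^e$. Consequently
\[
\#C(\Q)\le\#T\cdot\bigl(2^{e}\,\Csm+c(g,2^e)\bigr).
\]
\end{cor}

\begin{proof}
The functions $l_1,\dots,l_g,\hat h_{L_1},\dots,\hat h_{L_e}$ are $r+1$ polynomials on the $r$-dimensional space $J(\Q)\otimes\Q_p$. Perron's theorem~\cite{Plo} says that $r+1$ polynomials in $r$ variables, of degrees at most $d_1,\dots,d_{r+1}\ge1$, satisfy a nonzero relation of weighted degree at most $\prod d_i$, where the $i$th variable has weight $d_i$. We obtain a relation $Q$ of weighted degree at most $2^e$, with weight $1$ for the $l_i$ and weight $2$ for the heights.

Every rational point is a zero of $Q(l_1,\dots,l_g,h_1+t_1,\dots,h_e+t_e)$ for some $t\in T$. This function has length at most $2^e$. It is nonzero, because the $l_i$ and $h_j$ are algebraically independent~\cite[\S7.2]{BMS}. Now apply Theorem~\ref{T:main}(a).
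\end{proof}

\subsection{Optimality of the coefficient}
It remains to prove Theorem~\ref{T:QC}(c). The idea is to vary $C$ among quadratic twists which are trivial over $\Q_p$, so that a multiple of $F$ approaches a product of two abelian integrals. Fix $p\ge5$. For squarefree $d>0$, let
\[
E_d\colon dw^2=u^3-u,\qquad C_d\colon y^2=3d\,x(9x^4+14x^2+9).
\]
If $d\equiv1\pmod p$, we identify these curves over $\Q_p$ with $E_1$ and $C_1$. They have good reduction at $p$.

Fix a good log function on $\cO(2O)$ over $E_1\otimes\Q_p$, in the sense of~\cite[\S4.2]{BMS}, and normalize the id\`ele class character to be $\log$ on $\Z_p^\times$. Let $\hat h$ be the resulting quadratic height on $E_d(\Q)$, and let $\log_E$ be the elliptic logarithm of $E_1$. If $E_d(\Q)$ has rank one, then $\hat h=\beta_d\log_E^2$ for some $\beta_d\in\Q_p$.

\begin{lemma}\label{L:twists}
There are $d\equiv1\pmod p$ such that $E_d(\Q)$ has rank one and $|\beta_d|_p$ is arbitrarily large.
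\end{lemma}

\begin{proof}
Let $k\ge1$ and $a_0\in\{1,1+p\}$. We look for primes $q_1,\dots,q_4$ with
\[
q_1\equiv q_2\equiv3\pmod 8,\qquad q_1\equiv-1\pmod p,\qquad q_2\equiv a_0\pmod{p^2},
\]
and with $q_3=a+q_2$ and $q_4=a-q_2$, where $a=144p^{2k}q_1$. These are four affine-linear forms in two variables. Their linear parts are pairwise non-proportional, they are positive on an open cone, and no prime divides all values of their product. By Green and Tao~\cite[Corollary~1.7]{GT}, they are simultaneously prime infinitely often. Put $d=q_1q_2q_3q_4$. Then $d\equiv1\pmod p$, and
\[
P=(a/q_2,\ 12p^k/q_2^2)\in E_d(\Q).
\]
The point $P$ differs from $(0,0)$ but has the same reduction, so it has infinite order.

\emph{The rank.} Let $[\cdot/q]\in\F_2$ be the additive Legendre symbol. Let $\mathsf{M}$ be the matrix with entries $[q_j/q_i]$ for $i\ne j$ and with row sums zero, and let $\mathsf{D}_m=\operatorname{diag}([m/q_i])$. Monsky's formula~\cite[Appendix]{HB94} says that the $2$-Selmer group of $E_d$, modulo the image of $E_d[2]$, has dimension equal to the corank of
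\[
\begin{pmatrix}\mathsf{M}+\mathsf{D}_2&\mathsf{D}_2\\ \mathsf{D}_2&\mathsf{M}+\mathsf{D}_{-2}\end{pmatrix}.
\]
Our primes are $3,3,3,5$ modulo $8$, so $\mathsf{D}_2=1$ and $\mathsf{D}_{-2}=\operatorname{diag}(0,0,0,1)$. Put $\epsilon=[q_1/q_2]$. The relations among the $q_i$ and quadratic reciprocity show that $\mathsf{M}$ is obtained by adding $\epsilon$ to every entry of the matrix with rows $0110$, $0000$, $0101$, $0011$. The corank above is that of $(\mathsf{M}+\mathsf{D}_{-2})(\mathsf{M}+1)+1$. The rows of this matrix are
\[
1011,\ 0100,\ 0100,\ 0110\quad(\epsilon=0),\qquad 0100,\ 1011,\ 1011,\ 0110\quad(\epsilon=1).
\]
In both cases the corank is one. Hence $E_d(\Q)$ has rank one.

\emph{The height.} View $(a,q_2)$ as a vector in the fiber at $P$ of $\cO(-2O)=u^*\cO(-1)$. Duplication lifts to these vectors as
\[
(a_1,a_2)\mapsto\bigl((a_1^2+a_2^2)^2,\ 4a_1a_2(a_1^2-a_2^2)\bigr).
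\]
This map fixes $(1,0)$, which we use as rigidification. It also preserves the set of coprime pairs of integers of opposite parity. By Tate's limit formula, all canonical valuations of $(a,q_2)$ vanish. Therefore
\[
-\hat h(P)=\log q_2+\mu(P),
\]
where $\mu(P)$ is the value of the log function of $\cO(-2O)$ at $(u(P),1)$. The function $\mu$ is continuous on $E_1(\Q_p)\setminus\{O\}$ and does not depend on $d$.

For one of the two choices of $a_0$ we have $|\log a_0+\mu(0,0)|_p\ge1/p$. Make this choice and let $k\to\infty$. Then $P\to(0,0)$ in $E_1(\Q_p)$. So $\log_EP\to0$, while eventually $|\hat h(P)|_p\ge1/p$. Hence $|\beta_d|_p\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:QC}\textup{(c)}]
Take $d$ as in Lemma~\ref{L:twists} and $C=C_d$, with base point $\infty$. There are two maps
\[
\pi_\pm\colon C\to E_d,\qquad(x,y)\mapsto\Bigl(\frac{3(x+x^{-1})\pm2}{4},\ \frac{y(x\pm1)}{8d\,x^2}\Bigr).
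\]
Both pull back $O$ to $(0,0)+\infty$, and they pull back $du/w$ to the same nonzero multiple of $(x\mp1)\,dx/y$. So they induce an isogeny $J\to E_d^2$. Hence $J(\Q)$ has rank $2$, and its closure has finite index in $J(\Q_p)$. The bundle $L=\pi_+^*\cO(2O)\otimes\pi_-^*\cO(-2O)$ is nonzero in $\NS(J)$ and trivial on $C$. Thus the hypotheses of Theorem~\ref{T:QC} hold, and $0=F(\infty)\in T$.

Two good log functions on $L$ differ by a quadratic form in abelian logarithms. Indeed, each is determined by its curvature~\cite[\S4.2]{BMS}, and two curvatures differ by a symmetric tensor in the holomorphic forms. This quadratic form cancels in~\eqref{eq:F}. We may therefore compute $F$ with the log function pulled back from $E_1\otimes\Q_p$. This gives
\[
F=\beta_d\bigl((\log_E\circ\pi_+)^2-(\log_E\circ\pi_-)^2\bigr)-\log_p\circ1=a'\beta_d\,I_0I_1-\log_p\circ1,
\]
where $I_j=\int_\infty x^j\,dx/y$ on $C_1$. Neither the constant $a'\ne0$ nor the function $\log_p\circ1$ on $C_1(\Q_p)$ depends on $d$.

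The number $\#E_1(\F_p)$ is divisible by $4$ and less than $4p$. So $\#J(\F_p)=\#E_1(\F_p)^2$ is prime to $p$, and $I_j$ takes values in $p\Z_p$. The reduction of $x^j\,dx/y$ vanishes at only one point. On every other residue class, $I_j/p$ reduces to a polynomial of degree one, so $I_j$ has exactly one zero there, and it is simple.

A common zero of $I_0$ and $I_1$ maps to a torsion point of the Jacobian of $C_1$. By Raynaud's theorem~\cite{Ray}, the number $c_2$ of such points in $C_1(\overline{\Q})$ is finite, and it does not depend on $p$. So $I_0I_1$ has at least $2\,\#C(\F_p)-2-2c_2$ simple zeros in $C_1(\Q_p)$. As $|\beta_d|_p\to\infty$, the power series of $F/(a'\beta_d)$ on each residue class converges to that of $I_0I_1$. By Hensel's lemma, $F$ has a zero near each of these simple zeros once $|\beta_d|_p$ is large enough. This proves the claim with $c_0=2+2c_2$.
\end{proof}

\begin{thebibliography}{KRZB}

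\bibitem[AW]{AW} M. Artin and G. Winters, \emph{Degenerate fibres and stable reduction of curves}, Topology 10 (1971).

\bibitem[BD1]{BD18} J. S. Balakrishnan and N. Dogra, \emph{Quadratic Chabauty and rational points I: $p$-adic heights}, Duke Math. J. 167 (2018).

\bibitem[BD2]{BD19} J. S. Balakrishnan and N. Dogra, \emph{An effective Chabauty--Kim theorem}, Compos. Math. 155 (2019).

\bibitem[Be1]{BesT} A. Besser, \emph{Coleman integration using the Tannakian formalism}, Math. Ann. 322 (2002).

\bibitem[Be2]{BesP} A. Besser, \emph{Finite and $p$-adic polylogarithms}, Compos. Math. 130 (2002).

\bibitem[BMS]{BMS} A. Besser, J. S. M\"uller and P. Srinivasan, \emph{$p$-adic adelic metrics and Quadratic Chabauty I}, arXiv:2112.03873.

\bibitem[Bet]{Bet} L. A. Betts, \emph{Weight filtrations on Selmer schemes and the effective Chabauty--Kim method}, Compos. Math. 159 (2023).

\bibitem[Bom]{Bom} E. Bombieri, \emph{Counting points on curves over finite fields (d'apr\`es S. A. Stepanov)}, S\'eminaire Bourbaki, Exp. 430 (1973).

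\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[Col]{Col} R. F. Coleman, \emph{Effective Chabauty}, Duke Math. J. 52 (1985).

\bibitem[DGH]{DGH} V. Dimitrov, Z. Gao and P. Habegger, \emph{Uniformity in Mordell--Lang for curves}, Ann. of Math. 194 (2021).

\bibitem[DR]{DR} B. Dwork and P. Robba, \emph{Effective $p$-adic bounds for solutions of homogeneous linear differential equations}, Trans. Amer. Math. Soc. 259 (1980).

\bibitem[GW]{GW} A. Ghosh and K. Ward, \emph{The number of roots of polynomials of large degree in a prime field}, arXiv:1210.1893.

\bibitem[GT]{GT} B. Green and T. Tao, \emph{Linear equations in primes}, Ann. of Math. 171 (2010).

\bibitem[Had]{Had} M. Hadian, \emph{Motivic fundamental groups and integral points}, Duke Math. J. 160 (2011).

\bibitem[HB1]{HB94} D. R. Heath-Brown, \emph{The size of Selmer groups for the congruent number problem II}, with an appendix by P. Monsky, Invent. Math. 118 (1994).

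\bibitem[HB2]{HB96} D. R. Heath-Brown, \emph{An estimate for Heilbronn's exponential sum}, in: Analytic number theory, Vol. 2, Birkh\"auser, 1996.

\bibitem[KL]{KL} E. Katz and D. Litt, \emph{$p$-adic iterated integration on semistable curves}, arXiv:2202.05340.

\bibitem[KRZB]{KRZB} E. Katz, J. Rabinoff and D. Zureick-Brown, \emph{Uniform bounds for the number of rational points on curves of small Mordell--Weil rank}, Duke Math. J. 165 (2016).

\bibitem[KP]{KP} P. Koymans and C. Pagano, \emph{Elliptic curves of rank one over every number field}, preprint (2025).

\bibitem[LT]{LT} D. Lorenzini and T. J. Tucker, \emph{Thue equations and the method of Chabauty--Coleman}, Invent. Math. 148 (2002).

\bibitem[MP]{MP} W. McCallum and B. Poonen, \emph{The method of Chabauty and Coleman}, Panor. Synth\`eses 36 (2012).

\bibitem[P{\l}o]{Plo} A. P{\l}oski, \emph{Algebraic dependence of polynomials after O. Perron and some applications}, in: Computational commutative and non-commutative algebraic geometry, IOS Press, 2005.

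\bibitem[Ray]{Ray} M. Raynaud, \emph{Courbes sur une vari\'et\'e ab\'elienne et points de torsion}, Invent. Math. 71 (1983).

\bibitem[Sto]{Sto} M. Stoll, \emph{Uniform bounds for the number of rational points on hyperelliptic curves of small Mordell--Weil rank}, J. Eur. Math. Soc. 21 (2019).

\bibitem[Vol]{Vol} V. Vologodsky, \emph{Hodge structure on the fundamental group and its application to $p$-adic integration}, Mosc. Math. J. 3 (2003).

\bibitem[Zyw]{Zyw} D. Zywina, \emph{Rank one elliptic curves and rank stability}, preprint (2025).

\end{thebibliography}

\end{document}
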